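\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theor]{Question}

\def\FF{\mathbb F}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\CC{\mathbb C}\def\NN{\mathbb N}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\bC{\mathbf C}\def\bE{\mathbf E}\def\bK{\mathbf K}\def\bO{\mathbf O}\def\bP{\mathbf P}
\def\gm{\mathfrak m}\def\gB{\mathfrak B}
\def\cl{\operatorname{cl}}\def\card{\operatorname{card}}\def\Aut{\operatorname{Aut}}
\def\Spec{\operatorname{Spec}}\def\Proj{\operatorname{Proj}}\def\Frac{\operatorname{Frac}}
\def\wh{\widehat}\def\ol{\overline}\def\wt{\widetilde}

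\begin{document}

\title[The Fargues--Fontaine curve and cardinality]{The Fargues--Fontaine curve depends only on the cardinality of its field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_F$ be the algebraic Fargues--Fontaine curve attached to a fixed $p$-adic field and to an algebraically closed perfectoid field $F$ of characteristic $p$. Kedlaya and Temkin showed that the continuous automorphisms of $F$ need not act transitively on the closed points of $X_F$. We prove that the automorphism group of the scheme $X_F$ always does, and that $X_F$ and $X_{F'}$ are isomorphic if and only if $F$ and $F'$ have the same cardinality. This follows from an analogue of Steinitz's theorem: the graded period ring carries a natural dependence relation, which refines topological algebraic dependence, and any bijection between two bases extends to an isomorphism of period rings.
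\end{abstract}

\maketitle

\section{Introduction}

\subsection{Recollections}
An {\em analytic field} is a complete real valued field. We fix a finite extension $E/\QQ_p$ with residue field $\FF_q$. By a {\em base field} we mean an algebraically closed and non-trivially valued analytic field $F$ containing $\FF_q$. Fargues and Fontaine \cite{FF} attach to it a graded $E$-algebra $P(F)$ and a curve $X_F=\Proj P(F)$, whose closed points classify the untilts of $F$ up to Frobenius.

The curve resembles a projective line, and one would like to know whether all of its points are alike. Fargues and Fontaine asked if, for $E=\QQ_p$ and $F=\CC_p^\flat$, every residue field is isomorphic to $\CC_p$ as a topological field. Equivalently, do the continuous automorphisms of $F$ act transitively on the closed points? Kedlaya and Temkin \cite{KT} showed that they do not. The reason is that $F$ has non-invertible continuous endomorphisms, a phenomenon which goes back to \cite{MR}. Temkin studied it systematically in \cite{topdeg} and \cite{small}. He proved that the algebraically closed analytic subextensions of $\wh{k(t)^a}/k$ form an interval, and in \cite[\S3.3]{small} he attached to each closed point a radius, which measures the failure of its residue field to be $\CC_p$.

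These results concern the curve together with the topology it inherits from $F$. They leave open what the scheme $X_F$ itself knows about $F$ and about its own points. We are not aware of an earlier example of non-isomorphic base fields with isomorphic curves, nor of a proof that the curve determines the field.

\subsection{Main results}
We settle both questions.

\begin{theor}\label{mainth}
Let $F$ and $F'$ be base fields. The $E$-schemes $X_F$ and $X_{F'}$ are isomorphic if and only if $\card F=\card F'$. In this case, for any closed points $x\in X_F$ and $x'\in X_{F'}$ there is an isomorphism taking $x$ to $x'$.
\end{theor}

In particular, $\Aut_E(X_F)$ is transitive on closed points, and the radius of \cite{small} is not an invariant of the pointed scheme. The value group of $F$, its residue field, its topological transcendence degree and its spherical completeness cannot be read from $X_F$. For example, $\CC_p^\flat$ and its spherical completion have the same curve. It also follows that Fontaine's ring $B_e=B_{\rm cris}^{\varphi=1}$ of a complete algebraically closed field $C/\QQ_p$ depends only on $\card C$. By Le Bras's theorem \cite{LB}, the same is true for the abstract category of Banach--Colmez spaces over $C$.

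We deduce Theorem~\ref{mainth} from a statement about the rings $P(F)$. In \S\ref{closuresec} we define a closure operator on $V(F)=P_1(F)$, using only the graded ring structure.

\begin{theor}\label{steinitzth}
This operator is a pregeometry of dimension $\card F$, and the closure of the empty set is $\{0\}$. Any bijection from a basis of $V(F)$ to a basis of $V(F')$ extends to an isomorphism of graded $E$-algebras $P(F)\simeq P(F')$.
\end{theor}

The proof has three steps. First, we show that every coherent subsheaf of the sheaf of K\"ahler differentials of $X_F$ has negative slopes, see Theorem~\ref{negth}. This is a Schanuel type inequality. It implies that any dominant morphism from $X_F$ to a smooth $E$-variety is very free. Second, we show that dependence of bounded complexity survives in limits where the base field varies, see Theorem~\ref{specth}. Third, we join a basis of $V(F)$ to a standard Gauss point by a path in a Berkovich space, and we prove that the whole ring $P(F)$ can be transported along this path, see Theorem~\ref{transportth}.

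\subsection{Related work}
Theorem~\ref{steinitzth} is an analogue, for period rings, of Zilber's categoricity conjecture for the complex exponential field \cite{Zi}. We take from that subject the use of a predimension, Kirby's comparison \cite{Ki} of the closures defined by non-singular systems and by derivations, which rests on \cite{Ax}, and Wilkie's idea \cite{Wi} of obtaining homogeneity by analytic continuation. Lemma~\ref{growthlem} adapts the algebraicity criteria for positive foliations of Bost \cite{Bo} and Bogomolov--McQuillan \cite{BM}. Transport of \'etale coverings along Berkovich paths is due to de Jong \cite{dJ}. Lemma~\ref{newtonlem} is related to the Jacobian criterion of \cite[\S IV.4]{FS} and to the theorem of Howe and Li \cite{HL} that certain transverse intersections with Banach--Colmez spaces are $p$-adic manifolds. A different Ax--Schanuel statement, for local Shimura varieties, is conjectured in \cite{HK}.

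\section{The period ring and its limits}

\subsection{The curve}

\subsubsection{Basic facts}
Fix a uniformizer $\pi\in E$ and set $|\pi|=q^{-1}$. Let $B$ be the completion of $W_{\cO_E}(F^\circ)[1/\pi,1/[\varpi]]$, where $\varpi$ is a pseudo-uniformizer of $F$, for the norms $|\sum[a_j]\pi^j|_\rho=\sup_j|a_j|\rho^j$ with $0<\rho<1$. Then $P=P(F)=\bigoplus_{d\ge0}P_d$, where $P_d=B^{\varphi=\pi^d}$. We write $V=P_1$ and $X=X_F$. The following results of \cite[Chapters 1, 4, 6, 8]{FF} will be used freely. For (C3), see also \cite[Proposition II.2.2]{FS}.

(C1) $P$ is a domain and $P_0=E$. A non-zero homogeneous element of positive degree is a product of elements of $V$, uniquely up to order and scalars. The scheme $X$ is integral, noetherian, regular and one-dimensional, and $H^0(X,\cO(d))=P_d$. A non-zero $t\in V$ has a single simple zero $x$, and every closed point arises in this way. The residue field at $x$ is algebraically closed, and $V/Et$ is the fiber of $\cO(1)$ at $x$.

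(C2) Every vector bundle is a sum of stable bundles $\cO(\lambda)$ with $\lambda\in\QQ$, and $\cO(\lambda)\otimes\cO(\mu)$ is a sum of copies of $\cO(\lambda+\mu)$. The space $H^0(\cO(\lambda))$ is zero for $\lambda<0$ and infinite-dimensional for $\lambda>0$, and $H^1(\cO(\lambda))=0$ for $\lambda\ge0$. An extension $F\subseteq F'$ induces a flat morphism $X_{F'}\to X_F$, under which $\cO(\lambda)$ pulls back to $\cO(\lambda)$.

(C3) The norm $\|\cdot\|=|\cdot|_{1/q}$ is multiplicative and makes each $P_d$ a Banach space over $E$. The formula $\ell(a)=\sum_{j\in\ZZ}[a^{q^{-j}}]\pi^j$ defines a bijection from the maximal ideal $\gm_F$ onto $V$, which is additive for a formal group law on $\gm_F$. Thus $\|\ell(a)-\ell(a')\|=\nu(|a-a'|)$, where $\nu(r)=\max_jr^{q^{-j}}q^{-j}$ is a homeomorphism $[0,1)\to[0,\infty)$.

For the trivially valued field $k=\ol\FF_q$ we set $P(k)=E$.

\subsubsection{Positivity}
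A quasi-coherent sheaf $\cG$ of finite generic rank is {\em non-negative} (resp. {\em positive}) if its generic fiber is spanned by the images of maps $\cO(\lambda)\to\cG$ with $\lambda\ge0$ (resp. $\lambda>0$). A vector bundle is {\em negative} if all of its slopes are negative. By (C2), a coherent sheaf is non-negative if and only if it has no non-zero map to a negative bundle, and if and only if $\operatorname{Hom}(\cG,\cO)$ is finite-dimensional. A general $\cG$ is non-negative if and only if all of its sufficiently large coherent subsheaves are. Hence non-negative sheaves are closed under quotients and extensions.

A torsion-free $\cG$ of finite rank has a largest non-negative subsheaf $\cG^+$, which is saturated. The quotient $\cG/\cG^+$ is a negative vector bundle. Indeed, its coherent subsheaves are negative, so their degrees are bounded above, and an increasing chain of those of full rank must stop.

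\subsection{Ultraproducts}

\begin{lem}\label{contlem}
Let $Q$ be a homogeneous polynomial over $E$ and let $a\in\gm_F^N$. Then $\|Q(\ell(a_1),\dots,\ell(a_N))\|$ depends only on the seminorm induced by $a$ on $\FF_q[T_1,\dots,T_N]$, and it is continuous for pointwise convergence of these seminorms.
\end{lem}
\begin{proof}
For $|a_j|\le r<1$ the series $\ell(a_j)$ converge uniformly. Truncate them, expand the result in $W_{\cO_E}(\FF_q[T^{1/q^\infty}])[1/\pi]$, and truncate again. This shows that $Q(\ell(a))$ is a uniform limit of finite sums $\sum_j[Q_j(a)]\pi^j$, with $Q_j\in\FF_q[T^{1/q^\infty}]$ independent of $a$. Such a sum has norm $\max_j|Q_j(a)|q^{-j}$.
\end{proof}

Let $\cU$ be an ultrafilter on a set which indexes base fields $F_i$. Statements about $i$ are always meant for $\cU$-almost all $i$. The bounded families, modulo those whose norm tends to zero, form a base field $F_\cU$. In the same way we form the metric ultraproduct of the spaces $P_d(F_i)$.

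\begin{lem}\label{ultralem}
The metric ultraproduct of the $P_d(F_i)$ is isometrically identified with $P_d(F_\cU)$, compatibly with products.
\end{lem}
\begin{proof}
Send the class of $(\ell(a_i))_i$ to $\ell((a_i)_i)$. By (C1) and (C3), the graded rings on both sides are generated by such elements. By Lemma~\ref{contlem}, any homogeneous polynomial in them has the same norm on both sides.
\end{proof}

So a bounded family $f_i\in P_d(F_i)$ has a {\em limit} $\bar f\in P_d(F_\cU)$. A finite-dimensional normed space over $E$ has an orthogonal basis with norms in $[|\pi|,1]$. Since $E$ is locally compact, it follows that the limits of bounded families from $m$-dimensional subspaces $W_i\subset P_d(F_i)$ form an $m$-dimensional subspace.

\section{The closure operator}\label{closuresec}

\subsection{Rigid extensions}

\subsubsection{Definitions}
By a {\em subalgebra} we mean a graded $E$-subalgebra of $P$, and generators are always homogeneous. Let $\cD$ be the sheaf on $X$ associated with the graded module $\Omega_{P/E}$. It is an extension of $\cO$ by $\Omega_{X/E}$. For a subalgebra $R$, let $\cD_R\subseteq\cD$ be the subsheaf generated by $dR$. Thus $\cD/\cD_R$ is associated with $\Omega_{P/R}$.

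Let $A=R[y_1,\dots,y_N]$ be finitely generated over $R$. As the characteristic is zero, $\cD_A/\cD_R$ is the quotient by a torsion subsheaf of the sheaf associated with $\Omega_{A/R}\otimes_AP$. Its dual $\cT_{A/R}\subseteq\bigoplus\cO(\deg y_j)$ is therefore the kernel of the Jacobian matrix of finitely many relations. The global sections of $\cT_{A/R}$ are the $R$-derivations $A\to P$ of degree zero.

We say that $A$ is {\em rigid} over $R$ if $\cD_A/\cD_R$ is non-negative. Equivalently, these derivations form a finite-dimensional space over $E$. By (C2), this condition is not affected by extending $F$. The {\em closure} $\cl(R)$ is the union of all rigid extensions of $R$, and $R$ is {\em closed} if $\cl(R)=R$. The closure of a set is the closure of the subalgebra it generates.

\begin{lem}\label{closurelem}
(i) Towers and composita of rigid extensions are rigid. The operator $\cl$ is idempotent and of finite character.

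(ii) Adjoining to $R$ a homogeneous algebraic element, or the linear factors of a non-zero homogeneous element of $R$, gives a rigid extension. In particular, a closed subalgebra is generated in degree one.

(iii) $\cD$ is torsion-free, and so is $\cD/\cD_R$ for any closed $R$.
\end{lem}
\begin{proof}
(i) The first claim holds since non-negativity passes to extensions and quotients. The sheaf $\cD_{E[y]}\cap\cD_R$ is coherent, so it lies in $\cD_{R_0}$ for a finitely generated $R_0\subseteq R$. Hence if $R[y]$ is rigid over $R$, then $R_0[y]$ is rigid over $R_0$. The second claim follows.

(ii) The algebraic case is clear. Suppose that $\prod t_j^{e_j}\in R$, where the $t_j\in V$ are pairwise non-proportional. An $R$-derivation $D$ of degree zero satisfies $\sum e_jD(t_j)/t_j=0$. So $D(t_j)/t_j$ has no pole and lies in $E$.

(iii) Let $0\ne t\in V$. The localization $P_{tP}$ is a discrete valuation ring with uniformizer $t$. Let $R$ be closed or equal to $E$. By (ii), the localization of $R$ at $R\cap tP$ is a field, or a discrete valuation ring with the same uniformizer. The residue characteristic is zero, so the extension of local rings is regular. By the N\'eron--Popescu theorem \cite[Tag 07GC]{St} it is a filtered colimit of smooth extensions, and hence its module of differentials is flat.
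\end{proof}

\subsubsection{Comparison with topological dependence}
The next lemma uses the small perturbations of a generator which underlie the constructions of \cite{KT} and \cite[\S3.1]{small}.

\begin{lem}\label{rigidlem}
Let $k\subseteq F$ be a base field or $\ol\FF_q$. Then $P(k)$ is closed in $P(F)$. In particular, $\cl(\emptyset)=E$, closures do not change when $F$ is extended, and the closure of a finite set is separable in each degree.
\end{lem}
\begin{proof}
Assume that $P(k)[y]$ is rigid over $P(k)$, where $y=\ell(a)\in V^N$ and $a\notin k^N$. Choose relations $\Phi(y)=0$ over $P(k)$ whose Jacobian matrix $J$ at $y$ has a finite-dimensional kernel $H\subset V^N$. Choose a continuous projection ${\rm pr}\colon V^N\to H$.

We claim that for some $C$ any two solutions $y',y''$ of $\Phi=0$ close enough to $y$ satisfy $\|y'-y''\|\le C\|{\rm pr}(y'-y'')\|$. Otherwise, rescaling differences of solutions gives a sequence $\xi_i$ with $|\pi|\le\|\xi_i\|\le1$, ${\rm pr}(\xi_i)\to0$ and $J\xi_i\to0$. Its limit in an ultrapower of $F$ lies in the kernel of $J$, which is still $H$ by (C2). So $\xi_i$ converges along the ultrafilter to a non-zero element of $H$ killed by ${\rm pr}$, which is absurd. Thus the solutions near $y$ form a totally bounded set.

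On the other hand, adjoin the $a_j$ to $k$ one at a time, taking completed algebraic closures. The result has the form $F_1=\wh{F_2(t)^a}$, where $F_2\supseteq k$ is complete and algebraically closed and $t\notin F_2$ is one of the $a_j$. If $|e|$ is smaller than the distance from $t$ to $F_2$, then $t\mapsto t+e$ defines an isometric $F_2$-embedding of $\wh{F_2(t)}$ into $F$. These embeddings tend pointwise to the identity as $e\to0$. Approximate the $a_j$ by algebraic elements and use continuity of roots. This shows that for all small enough $e$ there is an extension $\sigma_e\colon F_1\to F$ with $\sigma_e(a)$ in a prescribed neighborhood of $a$. Fix a small $e\ne0$. The tuples $\ell(\sigma_{\zeta e}(a))$ with $\zeta\in\ol\FF_q$ are infinitely many solutions near $y$, at mutual distance at least $\nu(|e|)$. This is a contradiction.

For the last claim, note that finitely many elements of $P$ lie in $P(k)$ for a separable $k$.
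\end{proof}

\subsection{The negativity theorem}

\subsubsection{A growth estimate}
Let $\bK$ be the graded ring obtained from $P$ by inverting the non-zero homogeneous elements. We regard generic fibers of sheaves as graded $\bK$-modules. A {\em graded subfield} of $\bK$ is a graded $E$-subalgebra in which the non-zero homogeneous elements are invertible.

\begin{lem}\label{growthlem}
Let $\cH$ be a torsion-free quotient of $\cD$, and let $\delta$ be the derivation with values in $\cH$ induced by $d$. Let $\cQ\subseteq\cH$ be a saturated subsheaf which is a negative bundle of rank $r$. Let $L$ be a graded subfield with homogeneous elements $x_1,\dots,x_r$ and commuting derivations $\partial_1,\dots,\partial_r$. Assume that the $\delta x_i$ form a generic basis of $\cQ$ and that $\delta f=\sum_i\partial_i(f)\delta x_i$ for all $f\in L$.

Let $f_1,\dots,f_N\in L$ be homogeneous and linearly independent over $C=L\cap\ker\delta$. Suppose that $gf_k\in P_{m_k}$ with $m_k\le m$, for some homogeneous $g\ne0$. Then $N\le2(1+2rm)^r$.
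\end{lem}
\begin{proof}
We can assume that $r>0$. Let $\cM_0=\bigoplus_k\cO(-m_k)$, and let $\cM_j$ be the subbundle whose generic fiber is given by the equations
$$\sum_ka_k\partial^\alpha f_k=0\qquad\text{for all }|\alpha|<j.$$
Then $\cM_j=0$ for large $j$. Indeed, otherwise the equations for all $\alpha$ have a non-zero homogeneous solution in $L$. Take one of minimal support with an entry equal to $1$. Its derivatives are solutions of smaller support, so its entries lie in $C$, contrary to the assumption.

The map $a\mapsto\sum a_kgf_k$ embeds $\cM_0/\cM_1$ into $\cO$. For $a\in\cM_{j+1}$ and $|\alpha|\le j$, differentiation gives
$$\sum_k\partial^\alpha(f_k)\,\delta a_k=-\sum_i\Big(\sum_ka_k\partial_i\partial^\alpha f_k\Big)\delta x_i.$$
Consider the $\cO$-linear map $\cM_{j+1}\to\cH\otimes\cM_0/\cM_{j+1}$ sending $a$ to $\delta a$. By the formula, its kernel is $\cM_{j+2}$ and its image lies generically in $\cQ\otimes\cM_j/\cM_{j+1}$. The latter subsheaf is saturated, so it contains the image. By induction, $\cM_j/\cM_{j+1}$ embeds into $\cQ^{\otimes j}$, whose slopes are at most $-j/r$.

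Let $N_j$ be the rank of $\cM_j/\cM_{j+1}$. Since $\deg\cM_0\ge-mN$, we obtain $\sum_jjN_j\le rmN$. Hence $N\le2\sum_{j\le2rm}N_j$. The last sum is at most the number of multi-indices $\alpha$ with $|\alpha|\le2rm$.
\end{proof}

\subsubsection{The theorem}
\begin{theor}\label{negth}
If $R$ is closed, then every coherent subsheaf of $\cE=\cD/\cD_R$ is a negative bundle.
\end{theor}
\begin{proof}
Let $L$ be a graded subfield finitely generated over $R$. Let $\cE_L\subseteq\cE$ be the saturated subsheaf spanned generically by $dL$, and set $\cQ_L=\cE_L/\cE_L^+$. Any coherent subsheaf lies in some $\cE_L$, so we should prove that $\cE_L^+=0$.

{\it Step 1. Prolongation.} Choose a homogeneous transcendence basis $x_1,\dots,x_r$, $y_1,\dots,y_s$ of $L$ over $R$ such that the $dx_i$ form a generic basis of $\cQ_L$. Then $\cE_L^+$ has a generic basis of the form $\omega_j=dy_j-\sum_ia_{ji}dx_i$ with homogeneous $a_{ji}\in\bK$. Let $L^\sharp=L(a_{ji})$. This is the field of definition of the generic fiber of $\cE_L^+$, so it does not depend on the choices.

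The exterior derivative induces an $\cO$-linear map
$$\beta_L\colon\cE_L^+\to\textstyle\bigwedge^2(\cE/\cE_L^+),\qquad\beta_L(\omega_j)=-\sum_ida_{ji}\wedge dx_i.$$
Its image in the torsion-free sheaf $\bigwedge^2(\cE/\cE_L)$ vanishes. Hence it induces a map $\cE_L^+\otimes\cQ_L^\vee\to\cE/\cE_L$, whose image is spanned generically by the $da_{ji}$. Therefore $\cE_{L^\sharp}/\cE_L$ is positive.

The map $\cQ_L\to\cQ_{L^\sharp}$ thus has a positive cokernel and a negative kernel. So $\deg\cQ_L\le\deg\cQ_{L^\sharp}\le0$, and the first inequality is strict unless the map is an isomorphism. Define $L_0=L$ and $L_{m+1}=L_m^\sharp$. Replacing $L$ by some $L_m$, we can assume that all maps $\cQ_{L_m}\to\cQ_{L_{m+1}}$ are isomorphisms. Denote this bundle by $\cQ$.

{\it Step 2. The leaves are algebraic.} Set $L_\infty=\bigcup L_m$ and $\cH=\cE/\bigcup\cE_{L_m}^+$. Then $\cH$ is torsion-free and $\cQ$ is saturated in it. For $f\in L_m$ we have $\delta f=\sum_i\partial_i(f)\delta x_i$ with $\partial_if\in L_{m+1}$, and these elements generate $L_{m+1}$ over $L_m$.

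The map $\cE_{L_m}^+\to\bigwedge^2\cH$ induced by $\beta_{L_m}$ takes $df-\sum_i\partial_i(f)dx_i$ to $-\sum_i\delta(\partial_if)\wedge\delta x_i$. So it lands in the negative bundle $\bigwedge^2\cQ$, and hence vanishes. This means that the $\partial_i$ commute, and Lemma~\ref{growthlem} applies to $L_\infty$.

The monomials of degree at most $m$ in $r+1$ given homogeneous elements have a common denominator, with numerators of degree $O(m)$. Their number has order $m^{r+1}$. So, by the lemma, $L_\infty$ is algebraic over $C(x)$, where $C=L_\infty\cap\ker\delta$. Choose a finite set $z$ of non-zero homogeneous elements of $C$ such that $L_0$ is algebraic over $R(z,x)$. The algebraic closure of $R(z,x)$ in $L_\infty$ is stable under the $\partial_i$, so it equals $L_\infty$. It follows that $\cE^+_{L_m}=\cE_{R(z)}$ for large $m$. In particular, $\cE_{R(z)}$ is non-negative.

{\it Step 3. The constants are rigid.} Write $z_j=f_j/g_j$, where $f_j,g_j\in P$ have no common zero, and let $A=R[f_j,g_j]_j$. Modulo $\cE_{R(z)}$ we have $df_j/f_j=dg_j/g_j$, so this form is a global section of $\cE/\cE_{R(z)}$. Hence the saturation of $\cD_A/\cD_R$ is non-negative. Choose in it a non-negative coherent subsheaf $\cG\supseteq\cD_A/\cD_R$.

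By Lemma~\ref{closurelem}(iii), $\cG\subseteq\cD_{\cl(A)}/\cD_R$. So $\cG\subseteq\cD_{A'}/\cD_R$ for some rigid extension $A'$ of $A$. Both $\cG$ and the quotient of $\cD_{A'}/\cD_R$ by $\cG$ are non-negative, so $A'$ is rigid over $R$. Thus $A'=R$, and $\cE_L^+\subseteq\cE_{R(z)}=0$.
\end{proof}

By Lemma~\ref{rigidlem} the theorem applies to $R=E$. This has two immediate consequences.

\begin{cor}
If $s\colon X\to Z$ is a dominant morphism to a smooth $E$-variety, then all slopes of $s^*T_Z$ are positive.
\end{cor}
\begin{proof}
The map $s^*\Omega_{Z/E}\to\Omega_{X/E}\subset\cD$ is injective.
\end{proof}

\begin{cor}\label{hilbcor}
A subalgebra $A$ of transcendence degree $r$ over $E$ satisfies $\dim_EA_{\le m}\le2(1+2rm)^r$ for all $m$.
\end{cor}
\begin{proof}
The saturation $\cQ$ of $\cD_A$ has $\cQ^+=0$, so it is a negative bundle of rank $r$. Apply Lemma~\ref{growthlem} with $\cH=\cD$ to the graded fraction field of $A$ and a homogeneous transcendence basis. Here $C=E$, because $E$ is algebraically closed in $\bK$.
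\end{proof}

\subsection{Independence}
For a tuple $c\in V^n$ we write $\cD_c=\cD_{E[c]}$.

\begin{lem}\label{indeplem}
The following conditions on $c\in V^n$ are equivalent:

(a) $c_j\notin\cl(c_1,\dots,c_{j-1})$ for all $j$;

(b) $\cD_c\simeq\cO(-1)^n$, and any coherent $\cG$ with $\cD_c\subseteq\cG\subseteq\cD$ has degree at most $-n$.
\end{lem}
\begin{proof}
Assume (a) and set $R_j=\cl(c_1,\dots,c_j)$. Then $c_j$ is transcendental over $R_{j-1}$, so $\cD_c\simeq\cO(-1)^n$. Filter $\cG$ by the subsheaves $\cG\cap\cD_{R_j}$. By Theorem~\ref{negth}, all graded pieces are negative bundles. At least $n$ of them are non-zero, so $\deg\cG\le-n$.

Condition (b) passes to subtuples, because adding the differential of an element of $V$ to $\cG$ lowers the degree by at most one. If $c_j$ lies in a rigid extension $A$ of $E[c_1,\dots,c_{j-1}]$, then $\deg\cD_A\ge-(j-1)$. This contradicts (b) for $(c_1,\dots,c_j)$.
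\end{proof}

We call such tuples {\em independent}. Condition (b) does not depend on the order, so $\cl$ has the exchange property on $V$. Thus it is a pregeometry, and we can speak of bases, also over a closed subalgebra.

\begin{cor}\label{degcor}
Let $c\in V^n$ be independent and let $A\supseteq E[c]$ be finitely generated.

(i) $A$ is rigid over $E[c]$ if and only if $\deg\cD_A=-n$. In this case $\cD_A$ is saturated in $\cD$, and $\cD_A/\cD_c$ is semistable of slope zero.

(ii) If the saturation of $\cD_A$ has degree at least $-n$, then $A\subseteq\cl(c)$.
\end{cor}
\begin{proof}
By (b), $\cD/\cD_c$ has no coherent subsheaf of positive degree. This gives (i). In (ii) it shows that the saturation modulo $\cD_c$ is non-negative. By Theorem~\ref{negth}, its image in $\cD/\cD_{\cl(c)}$ is zero. So $A$ is algebraic over $\cl(c)$, and we apply Lemma~\ref{closurelem}(ii).
\end{proof}

\section{Specialization}

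\subsection{The specialization theorem}
The equations which witness a dependence can degenerate in a limit. The following result shows that the dependence itself persists.

\begin{theor}\label{specth}
Let $y_i$ be a bounded family of tuples of homogeneous elements of $P(F_i)$, whose length and degrees do not depend on $i$. Assume that $\deg\cD_{E[y_i]}\ge-n$. Then the limit $\bar y$ lies in a finitely generated subalgebra $A\subset P(F_\cU)$ such that the saturation of $\cD_A$ has degree at least $-n$.
\end{theor}
\begin{proof}
Set $A_i=E[y_i]$. By Theorem~\ref{negth} the degrees are at most zero. So we can assume that $\deg\cD_{A_i}=-n$, and that the transcendence degree $r$ of $A_i$ is constant and positive.

{\it Step 1. No transcendence degree is lost.} Let $\bar A\subset P(F_\cU)$ be the subalgebra formed by the limits of all bounded families from the $A_i$. Then $\dim\bar A_{\le m}=\dim(A_i)_{\le m}$ for each fixed $m$. Some $r$ entries of $y_i$ are algebraically independent. Together with Corollary~\ref{hilbcor}, this shows that $\dim\bar A_{\le m}$ grows exactly like $m^r$. Applying the corollary again, now in $P(F_\cU)$, we find that $\bar A$ has transcendence degree $r$.

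Choose a homogeneous transcendence basis $\bar x$ of $\bar A$, and represent it by a bounded family of $r$-tuples $x_i$ in $A_i$. The same comparison of growth shows that $x_i$ is algebraically independent. We will prove that $A=E[\bar x,\bar y]$ is as required.

Let $D$ be the sum of the degrees of the entries of $x_i$, and let $\omega_i$ be the exterior product of their differentials. We have $\det\cD_{A_i}\simeq\cO(-n)$. Under such an isomorphism, $\omega_i$ corresponds to an element $g_i\in P_{D-n}(F_i)$, and we normalize it so that $|\pi|\le\|g_i\|\le1$. The exterior products $dy_{i,I}$ of $r$ differentials of entries of $y_i$ correspond to elements $h_{i,I}$, which have no common zero. Thus
\begin{equation}\label{pluck}
g_i\,dy_{i,I}=h_{i,I}\,\omega_i.
\end{equation}
Let $\bar\omega\ne0$ be the exterior product of the differentials of $\bar x$. It suffices to prove that $\bar\omega/\bar g$ is regular at each closed point $v\in X_{F_\cU}$. Indeed, it is then a non-zero section of $(\det\cG)(n)$, where $\cG$ is the saturation of $\cD_A$. So $\deg\cG\ge-n$.

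{\it Step 2. The algebraic ultraproduct.} Let $\bE$ and $\bP_d$ be the ordinary ultraproducts of $E$ and of the $P_d(F_i)$, and let $\bP=\bigoplus_d\bP_d$. A superscript $\circ$ denotes the bounded elements. Then $\bE^\circ$ is a valuation ring with residue field $E$, and taking limits gives a surjection $\bP^\circ\to P(F_\cU)$. Our families define elements $x,y,g,h_I$ of $\bP$ and a form $\omega$.

By Corollary~\ref{hilbcor}, each entry of $y_i$ satisfies an irreducible equation over $E[x_i]$ whose degree is bounded independently of $i$. These equations express $dy_i$ through $dx_i$, and their ultraproducts express $dy$ through $dx$ by the same formulas. Hence \eqref{pluck} gives $g\,dy_I=h_I\omega$ in $\bigwedge^r\Omega_{\Frac(\bP)/\bE}$.

For a non-zero $t\in\bP_1$, the ring $\bP_{t\bP}$ is a discrete valuation ring containing $\bE$. So $\bigwedge^r\Omega_{\bP_{t\bP}/\bE}$ is torsion-free, as in Lemma~\ref{closurelem}(iii). Some $h_I$ is not divisible by $t$, and therefore
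\begin{equation}\label{regular}
\omega\in g\cdot\textstyle\bigwedge^r\Omega_{\bP_{t\bP}/\bE}.
\end{equation}

{\it Step 3. Flatness.} Let $\bO$ be obtained from $\bP^\circ$ by inverting the homogeneous elements whose limit does not vanish at $v$. Fix such an element $u$ of degree one, and set $M=\bigwedge^r\Omega_{\bO/\bE^\circ}$. Let $t\in\bP_1^\circ$ have a non-zero limit which vanishes at $v$. Since the norm is multiplicative, $t\bP\cap\bP^\circ=t\bP^\circ$. So $t\bO$ is a prime ideal with localization $\bP_{t\bP}$. We claim that $M/tM$ is flat over $\bO/t\bO$.

Let $\bC$ be the ultraproduct of the residue fields at the zeros of the $t_i$. It is algebraically closed, and $\bO/t\bO=\bC'[u^{\pm1}]$ for a subring $\bE^\circ\subseteq\bC'\subseteq\bC$. By (C1), a non-zero element of $\bC$ is the value of $w/u$ for some $w\in\bP_1$. We can choose $w_i$ of minimal norm in $w_i+Et_i$. Then $w=\lambda w'$, where $\lambda\in\bE^\times$, $w'\in\bP_1^\circ$ and $\bar w'\notin E\bar t$. Such a $w'$ is a unit of $\bO$. So every non-zero element of $\bC$ is the product of an element of $\bE^\times$ and a unit of $\bC'$. Also, the maximal ideal of $\bE^\circ$ maps to zero in the residue field of $v$, so it contains no unit of $\bC'$. Thus $\bC'$ is a valuation ring of $\bC$ of residue characteristic zero, with the same value group as $\bE^\circ$.

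It follows that $\Omega_{\bC'/\bE^\circ}$ is flat. To see this, build $\bC$ from $\bE$ by a transfinite sequence of algebraic closures and simple transcendental extensions. The value group never changes and the residue characteristic is zero, so an algebraic closure gives an ind-\'etale extension of valuation rings. If $K$ is algebraically closed, then factoring polynomials shows that the valuation ring of $K(z)$ is a filtered union of localizations of the polynomial rings $K^\circ[(z-a)/b]$, where $a,b\in K$ and $|b|=|z-a|$. So each step is ind-smooth.

Now consider the conormal sequence
$$0\to t\bO/t^2\bO\to\Omega_{\bO/\bE^\circ}/t\to\Omega_{(\bO/t\bO)/\bE^\circ}\to0.$$
The first term is free of rank one over a domain. It injects at the generic point because $\bE$ has characteristic zero, so the sequence is exact. The outer terms are flat, and the claim follows.

{\it Step 4. Conclusion.} By (C1), $g$ is the product of a unit of $\bO$ and of elements $t_1,\dots,t_e$ as in Step 3. Suppose that $\omega=t_1\cdots t_{j-1}\omega'$ with $\omega'\in M$. By \eqref{regular}, $\omega'$ is divisible by $t_j$ in the localization of $M$ at $t_j\bO$. Since $M/t_jM$ is torsion-free over $\bO/t_j\bO$, we get $\omega'\in t_jM$. By induction, $\omega\in gM$. Taking limits, we obtain that $\bar\omega/\bar g$ is regular at $v$.
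\end{proof}

\subsection{The dimension}

\begin{cor}\label{dimcor}
The pregeometry on $V(F)$ has dimension $\card F$.
\end{cor}
\begin{proof}
We have $\card V(F)=\card F\ge2^{\aleph_0}$, and closures of finite sets have cardinality at most $2^{\aleph_0}$ by Lemma~\ref{rigidlem}. So it suffices to find an independent set of cardinality $2^{\aleph_0}$. For this we can replace $F$ by a subfield $\wh{\FF_q((t))^a}$. Then $V$ is a Polish space without isolated points.

Let $\Delta_m\subset V^n$ be the set of tuples which are contained in some $y\in V^m$ with $\deg\cD_{E[y]}>-n$. A dependent $n$-tuple lies in a rigid extension of an algebra generated by a shorter independent tuple. So it lies in some $\Delta_m$, by Lemma~\ref{closurelem}(ii) and Corollary~\ref{degcor}(i). We claim that $\Delta_m$ is nowhere dense.

Otherwise its closure contains all tuples $\ell(a+e\zeta)$ with $\zeta\in\ol\FF_q^{\,n}$, for some $a\in\gm_F^n$ and a small $e\ne0$. Choose a sequence $\zeta_i$ such that each non-zero polynomial over $\ol\FF_q$ vanishes at only finitely many of its terms. In an ultrapower of $F$, the residues of the entries of $\bar\zeta$ are algebraically independent over the residue field of $F$. So $\ell(a+e\bar\zeta)$ is independent by Lemma~\ref{rigidlem}. But it is also a limit of elements of $\Delta_m$. After rescaling the auxiliary entries to make them bounded, Theorem~\ref{specth} contradicts Lemma~\ref{indeplem}(b).

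Thus the independent tuples are comeager in each $V^n$. Mycielski's theorem \cite[Theorem 19.1]{Ke} then provides a Cantor set in $V$ all of whose tuples of distinct elements are independent.
\end{proof}

\section{Transport along paths}

\subsection{Regular solutions}
By a {\em system} we mean a graded algebra
$$\wt A=E[T_1,\dots,T_n,Y_1,\dots,Y_N]/(\Phi_1,\dots,\Phi_m),$$
where $\deg T_j=1$, $\deg Y_j\ge0$ and the $\Phi_j$ are homogeneous. A {\em solution} in $F$ is a graded homomorphism $s\colon\wt A\to P(F)$. It is {\em rigid} if $s(\wt A)$ is rigid over $E[s(T)]$.

Let $J=\partial\Phi/\partial Y$, and let $S$ be a matrix whose rows are homogeneous generators of the syzygies of $\Phi$. Thus $S\Phi=0$ identically. A solution $s$ defines a complex of Banach spaces
$$\gB_0\xrightarrow{J(s)}\gB_1\xrightarrow{S(s)}\gB_2,$$
in which $\gB_0=\bigoplus P_{\deg Y_j}$, $\gB_1=\bigoplus P_{\deg\Phi_j}$, and $\gB_2$ is the analogous sum over the rows of $S$. We call $s$ {\em regular} if, over every base field extending $F$, this complex is exact at $\gB_1$ and $\ker J(s)$ is finite-dimensional. A regular solution is rigid.

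\begin{lem}\label{chartlem}
Let $c\in V^n$ be independent with $n\ge2$, and let $A$ be finitely generated with $E[c]\subseteq A\subseteq\cl(c)$. Then there are a system $\wt A\supseteq A$ with $T=c$ and a regular solution which extends the inclusion $A\subset P$.
\end{lem}
\begin{proof}
Enlarging $A$, we can assume that it is rigid over $E[c]$ and generated in degree one. Its generators have no common zero on $X$, since $n\ge2$. By resolution of singularities \cite{Hi}, there are $g_0,\dots,g_l\in A$ of a common degree such that the blow up of $\Proj A$ along $(g_j)$ is smooth. Write $g_j=hz_j$ in $P$, where the $z_j$ have no common zero. Set $\wt A=A[H,g_0/H,\dots,g_l/H]$ with a new variable $H$ of degree $\deg h$, and let $s(H)=h$.

Let $Z$ be the blow up of the punctured cone $\Spec A\setminus\{0\}$ along $(g_j)$. It is smooth. Let $U\subset\Spec\wt A$ be the locus where neither the generators of $A$ nor the $g_j/H$ all vanish. Then $U$ is a $\mathbb G_m$-torsor over $Z$, and $s$ maps $\Spec P\setminus\{0\}$ to $U$. So $\Omega_{U/E}$ pulls back to a bundle $\cW$ on $X$, which is an extension of $\cO$ by the bundle $\cW'$ coming from $\Omega_{Z/E}$.

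The bundle $\cW'$ embeds into $\cD$ and contains $\cD_A$ as a subsheaf of the same rank. By Corollary~\ref{degcor}(i), $\cW'=\cD_A$ and $\cW/\cD_c$ is a semistable bundle of slope zero. In particular, $\Spec\wt A$ is smooth over $E[T]$ along the image of $\Spec P\setminus\{0\}$. Therefore the sequence of bundles
$$0\to(\cW/\cD_c)^\vee\to\bigoplus\cO(\deg Y_j)\xrightarrow{J(s)}\bigoplus\cO(\deg\Phi_j)\xrightarrow{S(s)}\bigoplus\cO(f_j)$$
is exact, where the $f_j$ are the degrees of the syzygies. The first term has finite-dimensional $H^0$ and vanishing $H^1$. All of this is preserved by extensions of $F$.
\end{proof}

\begin{lem}\label{newtonlem}
Let $\cU$ be a non-principal ultrafilter on $\NN$, and let $\bar s$ be a regular solution in $F_\cU$.

(i) For any bounded family $c_i$ with limit $\bar s(T)$, there are solutions $s_i$ in $F_i$ with $s_i(T)=c_i$ and with limit $\bar s$.

(ii) Any family of solutions with limit $\bar s$ consists of regular solutions for almost all $i$.
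\end{lem}
\begin{proof}
Let $(c_i,y_i)$ be a bounded family with limit $(\bar s(T),\bar s(Y))$. We claim that for some $m$ the following holds for almost all $i$. If $\|y-y_i\|\le1/m$ and $S(c_i,y)z=0$, then there is a $w$ with
$$\|w\|\le m\|z\|,\qquad\|z-J(c_i,y)w\|\le\|z\|/2.$$
Otherwise we can choose $m_i\to\infty$ along $\cU$ and counterexamples $z_i$ for $m_i$ with $|\pi|\le\|z_i\|\le1$. Their limit lies in $\ker S(\bar s)$, so it equals $J(\bar s)\bar w$. A bounded family representing $\bar w$ gives a contradiction.

(i) Start with $y=y_i$, apply the claim to $z=\Phi(c_i,y)$, replace $y$ by $y-w$, and repeat. The quadratic error is $O(m^2\|z\|^2)$, and $\|\Phi(c_i,y_i)\|\to0$. So for almost all $i$ each step halves the bound on $\|z\|$. The process converges to a solution at distance at most $m\|\Phi(c_i,y_i)\|$ from $y_i$.

(ii) The solution $\bar s$ stays regular when the $F_i$ are extended, so it suffices to check the conditions over $F_i$ itself. At a solution we have $SJ=0$. So iterating the claim shows that $\ker S(s_i)$ is the image of $J(s_i)$. Finally, $\dim\ker J(s_i)\le\dim\ker J(\bar s)$, because passing to the limit preserves finite dimensions.
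\end{proof}

\subsection{Paths of fields}

\subsubsection{Lifting of paths}
The following lemma is a form of Whyburn's theorem on light open maps \cite{Wh}. We recall the proof, since our spaces need not be metrizable.

\begin{lem}\label{liftlem}
Let $Y$ be a compact Hausdorff space, and let $f\colon Y\to[a,b]$ be a continuous open map with totally disconnected fibers. Then any $y_0\in Y$ lies on a continuous section of $f$.
\end{lem}
\begin{proof}
We can assume that $f(y_0)=a$. Let $W$ be an entourage of $Y$. By openness and compactness there is an $\eta>0$ such that each $y$ is $W$-close to a point of every fiber over $[f(y)-\eta,f(y)+\eta]\cap[a,b]$. So there are chains $y_0,y_1,\dots$ with $W$-close consecutive points, lying over arbitrarily fine subdivisions of $[a,b]$. Let $\Gamma$ be a cluster point of these chains in the compact space of closed subsets of $Y$, as $W$ and the mesh shrink. Then $y_0\in\Gamma$ and $f(\Gamma)=[a,b]$.

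Suppose that a fiber of $\Gamma$ has two points. Then it is covered by two open sets with disjoint closures and meets both. The same is true for the part over a small interval of any chain close to $\Gamma$, which is impossible for small $W$. So $\Gamma$ is a closed graph, and hence the graph of a continuous section.
\end{proof}

\subsubsection{The total space}
Let $I$ be a compact interval. A {\em path of fields} over $I$ is given by an $\FF_q$-algebra $\cR$ with multiplicative seminorms $|\cdot|_\tau$ for $\tau\in I$. We require that each function $\tau\mapsto|a|_\tau$ is continuous, and that the completed fraction field $F_\tau$ of $\cR/\ker|\cdot|_\tau$ is a base field.

For $a,b\in\cR$, the element $\ell(b/a)\in V(F_\tau)$ is defined on the open set where $|b|_\tau<|a|_\tau$. Homogeneous polynomials in such elements will be called {\em basic sections}. Their norms are continuous in $\tau$ by Lemma~\ref{contlem}, and their values are dense in each $P_d(F_\tau)$. We provide $\coprod_\tau P_d(F_\tau)$ with the topology generated by the tubes
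$$\{(\tau,f):\tau\in U,\ \|f-\sigma(\tau)\|<\rho\},$$
where $\sigma$ is a basic section over an open set $U$. This topology is Hausdorff and first countable, and the ring operations and the norm are continuous.

If $\tau_i\to\tau$ along $\cU$, then $\cR$ induces an embedding of $F_\tau$ into the ultraproduct $F_\cU$ of the $F_{\tau_i}$. A bounded family $(\tau_i,f_i)$ converges to $(\tau,f)$ along $\cU$ if and only if $\bar f=f$ in $P(F_\cU)$.

\subsection{Continuation of solutions}
Fix a path of fields, and a tuple $c(\tau)\in V(F_\tau)^n$ of basic sections over $I$ with $n\ge2$. Assume that $c(\tau)$ is independent for every $\tau$, and set $R_\tau=\cl(c(\tau))$. In this subsection a {\em solution over $\tau$} is a solution $s$ in $F_\tau$ with $s(T)=c(\tau)$. The solutions of a given system over all $\tau\in I$ form a topological space $\Sigma$, through the values $s(Y)$.

We will use two facts repeatedly.

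(A) Let $s_i$ be rigid solutions over $\tau_i$, where $\tau_i\to\tau$ along $\cU$. Then the limit of any bounded family of elements of a fixed degree from $s_i(\wt A)$ lies in $R_\tau\subset P(F_\tau)$. To see this, apply Theorem~\ref{specth} to the tuple formed by $c(\tau_i)$, the given elements, and bounded rescalings of the generators. Then use Corollary~\ref{degcor} and Lemma~\ref{rigidlem}.

(B) The distances from a given element of $P_d(F_\tau)$ to the elements of $R_\tau$ of degree $d$ take countably many values. This holds because the latter form a separable ultrametric space.

\begin{lem}\label{extendlem}
Let $s_\tau$ be a continuous family of rigid solutions over an interval $I'\subseteq I$. Then it extends continuously to the closure of $I'$. The extended family satisfies $s_\tau(\wt A)\subseteq R_\tau$, and $\ker s_\tau$ does not depend on $\tau$.
\end{lem}
\begin{proof}
Let $f\in\wt A$ be homogeneous, and suppose that $f(\tau)=s_\tau(f)$ is non-zero on an open subinterval of $I'$ with endpoint $\tau_0$. We claim that $\log\|f(\tau)\|$ has a finite limit as $\tau\to\tau_0$. Otherwise, by the intermediate value theorem, there is a non-degenerate interval of numbers $\xi$ with the following property: there are $\tau_i\to\tau_0$ and $e_i\in\ZZ$ such that $\log\|\pi^{e_i}f(\tau_i)\|=\xi$. By (A), each such $\xi$ is the logarithm of the norm of an element of $R_{\tau_0}$. This contradicts (B).

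So $f(\tau)$ vanishes identically or nowhere on $I'$. In the second case its norm has a finite non-zero limit at each endpoint $\tau_0$ of $I'$. By (A), along any ultrafilter converging to $\tau_0$ the family $f(\tau)$ converges to an element of $R_{\tau_0}$.

Suppose that there are two different limits $f_0$ and $f_1$. Choose a basic section $\sigma$ with $\|\sigma(\tau_0)-f_0\|<\|f_1-f_0\|$. The cluster values of the continuous function $\|f(\tau)-\sigma(\tau)\|$ then fill a non-degenerate interval. By (A), each of them is a distance from $\sigma(\tau_0)$ to an element of $R_{\tau_0}$. This again contradicts (B).
\end{proof}

\begin{lem}\label{locallem}
Any regular solution $s_0$ over $\tau_0$ belongs to a continuous family of regular solutions over a neighborhood of $\tau_0$ in $I$.
\end{lem}
\begin{proof}
By Lemma~\ref{newtonlem}(ii), the regular solutions form an open subset of $\Sigma$. By Lemma~\ref{newtonlem}(i), its projection to $I$ is an open map. Choose a tuple of basic sections $\sigma$, a number $\rho>\|s_0(Y)-\sigma(\tau_0)\|$ and a compact interval $I'$ which is a neighborhood of $\tau_0$, such that
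$$\Sigma'=\{(\tau,s)\in\Sigma:\tau\in I',\ \|s(Y)-\sigma(\tau)\|\le\rho\}$$
consists of regular solutions. By (A), any ultrafilter on $\Sigma'$ converges, so $\Sigma'$ is compact.

By (B), we can decrease $\rho$ slightly so that no point of $\Sigma'$ over $\tau_0$ lies at distance exactly $\rho$ from $\sigma(\tau_0)$. By compactness, the same holds over all of $I'$ once $I'$ is shrunk. Then $\Sigma'$ is open in $\Sigma|_{I'}$, so $\Sigma'\to I'$ is open. Its fibers are ultrametric spaces, and Lemma~\ref{liftlem} applies.
\end{proof}

To iterate these two lemmas we need algebras whose rigidity cannot be lost at an endpoint. Let $c$ be an independent tuple. Call a finitely generated $A$ with $E[c]\subseteq A\subseteq\cl(c)$ {\em robust} over $c$ if the following holds: for every injective graded homomorphism $s\colon A\to P(F')$ with $s(c)$ independent, $s(A)$ is rigid over $E[s(c)]$.

\begin{lem}\label{robustlem}
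Any finite subset of $\cl(c)$ lies in an algebra which is robust over $c$.
\end{lem}
\begin{proof}
Choose $A_0=E[y]$ with $y\in V^N$ which contains the subset and is rigid over $E[c]$. Let $r$ be its transcendence degree. The $r$-fold exterior products $dy_{I}$ are proportional over $\Frac A_0$. Their ratios are given by elements $m_I\in A_0$ of a common degree $e$. Since the $dy_I$ generate $\det\cD_{A_0}$, we have
$$\deg\cD_{A_0}=e-r-\deg\gcd(m_I),$$
and the same formula holds for any injective image of $A_0$.

Let $A$ be obtained from $A_0$ by adjoining the linear factors of the non-zero $m_I$. An injective $s$ takes non-proportional linear factors to non-proportional ones, so it preserves the degree of the greatest common divisor. Hence $\deg\cD_{s(A_0)}=-n$. If $s(c)$ is independent, then $s(A_0)$ is rigid over $E[s(c)]$ by Corollary~\ref{degcor}(i). So is $s(A)$, by Lemma~\ref{closurelem}.
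\end{proof}

\subsection{The transport theorem}

\begin{theor}\label{transportth}
Let $F_\tau$ be a path of fields over $I$. Let $c(\tau)$ be a family of at least two basic sections of $V(F_\tau)$ over $I$, possibly infinite, which is independent for every $\tau$. Then for any $\tau_0,\tau_1\in I$ there is an isomorphism of graded $E$-algebras $\cl(c(\tau_0))\simeq\cl(c(\tau_1))$ taking $c(\tau_0)$ to $c(\tau_1)$.

Suppose in addition that $\cR$ contains a base field $F$ on which all $|\cdot|_\tau$ restrict to the given valuation. Then the isomorphism is the identity on the closure of those members of $c$ which are constant sections from $V(F)$.
\end{theor}
\begin{proof}
Let $c'$ be a finite subfamily with at least two members, and let $A$ be robust over $c'(\tau_0)$. Regard $A$ as a system with $T=c'(\tau_0)$. We claim that the inclusion of $A$ extends to a unique continuous family $s_\tau$ of injective solutions over $I$. All members of such a family are rigid, by robustness.

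Suppose that two such families $s,s'$ over an interval agree at one point. Then $s\otimes s'$ is a continuous family of rigid solutions of $A\otimes_{E[T]}A$. Its kernel is constant by Lemma~\ref{extendlem}, so $s=s'$. This proves uniqueness, and shows that there is a largest interval of existence. By Lemma~\ref{extendlem}, this interval is closed.

Let $\tau$ be a point of this interval. Apply Lemma~\ref{chartlem} to $s_\tau(A)$, and then apply Lemma~\ref{locallem}. We obtain a continuous family of rigid solutions of a larger system near $\tau$. Its kernel is constant, so its restriction to $A$ is injective. Hence the interval is also open in $I$, and the claim is proved.

By uniqueness, the maps $s_{\tau_1}$ are compatible with enlarging $c'$ and $A$. By Lemma~\ref{robustlem} they glue to a homomorphism $\cl(c(\tau_0))\to\cl(c(\tau_1))$. Each $s_{\tau_1}(A)$ is robust over $c'(\tau_1)$, so uniqueness also shows that transport in the opposite direction is its inverse.

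For the last assertion, let $A\subset P(F)$ be robust over a tuple of constant members. The constant inclusions $A\subset P(F_\tau)$ form a continuous family of injective solutions, and we use uniqueness once more. If there is only one constant member, the same argument applies, since the uniqueness proof does not use $n\ge2$.
\end{proof}

\section{The isomorphism theorem}

\subsection{Paths to the Gauss point}
We prove a relative form of Theorem~\ref{steinitzth}.

\begin{theor}\label{relativeth}
Let $k$ be a base field or $\ol\FF_q$, let $F$ and $F'$ be base fields extending $k$, and let $R\subseteq P(k)$ be a closed subalgebra. Then any bijection between bases of $V(F)$ and $V(F')$ over $R$ extends to an isomorphism of graded $R$-algebras $P(F)\simeq P(F')$.
\end{theor}
\begin{proof}
Index the two bases by one set $\Theta$, and write them as $\ell(a_\theta)$ and $\ell(a'_\theta)$. Multiplying corresponding members by the same power of $\pi$, we can assume that $|a_\theta|,|a'_\theta|\le1/2$. Let $k_\Theta$ be the completed algebraic closure of $k(T_\theta)_{\theta\in\Theta}$ for the Gauss valuation with all radii $1/2$. Let $P_\Theta$ be the closure in $P(k_\Theta)$ of $R$ and the $\ell(T_\theta)$. This algebra does not depend on $F$. So it suffices to construct an $R$-isomorphism $P(F)\simeq P_\Theta$ taking $\ell(a_\theta)$ to $\ell(T_\theta)$.

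Let $I=[0,1/2]$. Provide $F[\varepsilon_\theta]_{\theta\in\Theta}$ with the Gauss seminorms $|\cdot|_\tau$ for which all radii are $\tau$. We claim that they extend to a continuous family on the integral closure $\cR$ of this ring in an algebraic closure of its fraction field.

By Zorn's lemma, it suffices to extend a continuous family from a normal domain to its integral closure in a finite normal extension, with group $G$. The pairs consisting of $\tau$ and an extension of $|\cdot|_\tau$ form a compact Hausdorff space $Y$, for the topology of pointwise convergence. The finite group $G$ acts transitively on the fibers of the surjection $Y\to I$. So $Y/G=I$, the map is open, and Lemma~\ref{liftlem} gives the extension.

We obtain a path of fields with $F_0=F$. Let $c(\tau)$ consist of a basis of $R\cap V$, viewed as constant sections, and of the sections $\ell(a_\theta+\varepsilon_\theta)$. Then $c(0)$ is a basis of $V(F)$. For $\tau>0$, the element $a_\theta+\varepsilon_\theta$ has distance $\tau$ from the completed algebraic closure of the field generated by $F$ and the other $\varepsilon_{\theta'}$. So $c(\tau)$ is independent by Lemmas~\ref{rigidlem} and~\ref{indeplem}. By Corollary~\ref{dimcor}, it has at least two members.

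Theorem~\ref{transportth} now gives an $R$-isomorphism $P(F)=\cl(c(0))\simeq\cl(c(1/2))$. Since $|a_\theta|\le1/2$, the rule $T_\theta\mapsto a_\theta+\varepsilon_\theta$ extends to an isometric $k$-embedding $k_\Theta\to F_{1/2}$. By Lemma~\ref{rigidlem}, it identifies $P_\Theta$ with $\cl(c(1/2))$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{steinitzth} and \ref{mainth}]
Theorem~\ref{steinitzth} follows from Lemmas~\ref{rigidlem} and~\ref{indeplem}, Corollary~\ref{dimcor}, and Theorem~\ref{relativeth} with $k=\ol\FF_q$ and $R=E$.

The function field of $X_F$ has cardinality $\card F$, so isomorphic curves come from fields of the same cardinality. Conversely, assume that $\card F=\card F'$, and let $x$ and $x'$ be the zeros of $t\in V(F)$ and $t'\in V(F')$. Neither element lies in the closure of the empty set, so both extend to bases. These bases have the same cardinality. A bijection between them taking $t$ to $t'$ extends to an isomorphism of graded algebras, and it remains to apply $\Proj$.
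\end{proof}

\subsection{Applications}

\begin{cor}
There is a set of $\card F$ closed points of $X_F$ such that every permutation of it is induced by an automorphism of $X_F$. The group $\Aut_E(X_F)$ has cardinality $2^{\card F}$.
\end{cor}
\begin{proof}
Take the zeros of the members of a basis. The upper bound holds because the group acts faithfully on the function field.
\end{proof}

The next result is the analogue of Zilber's quasiminimality. It shows that the topology cannot be recovered from the ring even when parameters are allowed.

\begin{cor}
Let $W\subseteq V(F)$ be invariant under all graded $E$-automorphisms of $P(F)$ which fix a given finite set. For example, $W$ can be definable with parameters in the graded algebra. Then $W$ or its complement lies in a proper separable $E$-subspace of $V(F)$. In particular, no ball of positive radius is definable.
\end{cor}
\begin{proof}
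Let $R$ be the closure of the finite set. The subspace $R\cap V$ is separable by Lemma~\ref{rigidlem} and proper by Corollary~\ref{dimcor}. Any element of $V\setminus R$ extends to a basis over $R$. So, by Theorem~\ref{relativeth} with $k=F=F'$, the $R$-automorphisms act transitively on $V\setminus R$. Finally, a ball of positive radius and its complement both span $V$.
\end{proof}

\subsection{Further questions}
The assumption that $E$ has characteristic zero was used throughout \S\ref{closuresec} and in the specialization theorem. Also, our isomorphisms depend on the choice of bases. This leaves the following problems.

\begin{question}
(i) For $E=\FF_q((\pi))$, does the curve determine $F$?

(ii) For separable $F$ and $F'$, is an isomorphism $P(F)\simeq P(F')$ which is Borel in each degree necessarily induced, up to scalars, by an isomorphism of topological fields?
\end{question}

\end{document}
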